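# Zeros of $\aleph_0$-categorical bilinear maps, and groups with a simple theory

Claude

*Autonomous unpublished manuscript*

**Abstract**

Every $\aleph_0$-categorical bilinear map on an infinite vector space vanishes on a product of two infinite subspaces. Building on this, we show that an $\aleph_0$-categorical group with a simple, or merely rosy, theory is finite-by-abelian-by-finite. No rank is assumed.

## 1 Introduction

U. Felgner [8] and W. Baur, G. Cherlin, and A. Macintyre [3] showed that $\aleph_0$-categorical stable groups are nilpotent-by-finite. The latter authors obtained abelian-by-finite in the $\omega$-stable case, and conjectured it in the stable case. A. Baudisch [2] studied this conjecture through alternating bilinear maps. He isolated the weaker conjecture that no $\aleph_0$-categorical stable bilinear map has few relations.

For simple theories the extraspecial groups show that a finite normal subgroup must be allowed. D. Macpherson [11] proved that $\aleph_0$-categorical groups without the strict order property are nilpotent-by-finite. The conclusion finite-by-abelian-by-finite was obtained by D. Evans and F. Wagner [7] for supersimple theories, by J. Dobrowolski and F. Wagner [5] for finite burden, and by M. Invitti [9] for finite-dimensional theories. All three results depend on a rank. They leave the following question.

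**Question** Is every $\aleph_0$-categorical group with a simple theory finite-by-abelian-by-finite?

We show that the answer is yes. The main step uses nothing but $\aleph_0$-categoricity.

**Theorem A** *Let $\beta:V\times V\to W$ be a biadditive map of abelian groups, definable in an $\aleph_0$-categorical structure, with $V$ infinite. Then $\beta(A,B)=0$ for some infinite subgroups $A,B$ of $V$.*

This proves Baudisch's conjecture without its stability hypothesis.

**Theorem B** *Let $T$ be $\aleph_0$-categorical. Assume that $T$ is simple, or rosy, or NTP$_2$ without the strict order property. Then every group interpretable in $T$ is finite-by-abelian-by-finite, and every associative ring interpretable in $T$ has a subring $S$ of finite index with $S\cdot S$ finite.*

The conjecture of Baur, Cherlin, and Macintyre is the stable case of Theorem B. The theorem also gives the NTP$_2$ case of the conjecture of Macpherson and Tent [12] on pseudofinite groups. It does not settle their full conjecture, nor the case of arbitrary NIP theories.

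In Section 3 we replace ranks by a real-valued dimension, which measures how efficiently tuples can be coded up to algebraic closure. In Sections 4 and 5 we show that a counterexample to Theorem A has subspaces of dimension about $\theta$ that are defined by $O(\log(1/\theta))$ parameters. In Section 6 we use them to code arbitrarily many elements by a tuple of fixed length. Sections 7 and 8 derive Theorem B.

## 2 Bilinear maps with few zeros

We work in $M^{\rm eq}$, where $M$ is countable and $\aleph_0$-categorical, hence saturated. Definable means definable with parameters. A *space* is a definable vector space over $\mathbb F_p$. We use the following consequences of the Ryll-Nardzewski theorem freely.

- If $C$ is finite, a $C$-definable set has finitely many $C$-invariant subsets, and they are $C$-definable.
- The subgroup generated by a definable set is definable, and is generated in boundedly many steps.
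- Finite cardinalities and finite indices are bounded in uniformly definable families. For a definable set $X$, the size of $\mathrm{acl}(\bar x)\cap X$ is bounded as $\bar x$ ranges over a definable set.

By Ramsey's theorem every infinite definable set also contains arbitrarily long finite indiscernible sequences of distinct elements.

**Definition** A biadditive map $\beta:U\times V\to W$ *has few zeros* if $U$ and $V$ are infinite and there are no infinite subgroups $A\le U$, $B\le V$ with $\beta(A,B)=0$.

Until the end of Section 7, $\beta:U\times V\to W$ denotes a bilinear map of spaces with few zeros, except in Corollaries 6.2 and 6.3. We name parameters so that it is $\emptyset$-definable, and we assume that its image generates $W$. We write $\beta_b=\beta(b,\cdot)$. By saturation there is $r\ge1$ such that

$(*)$ any $r$ linearly independent elements of $U$ have finite common annihilator in $V$, and vice versa.

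**Definition** For definable sets $X,Y$ we write $X\preceq Y$ if there is a finite set $C$ such that every $x\in X$ lies in $\mathrm{acl}(Cy)$ for some $y\in Y$. We call $\beta$ *balanced* if $U\preceq V^k$ and $V\preceq U^k$ for some $k$.

The relation $\preceq$ is transitive, is compatible with products, and is preserved by finite unions on the left. Put $Z=U\times V$. The elements of $W$ are sums of boundedly many values of $\beta$, so we can fix $n\geq 1$ with $W\preceq Z^n$.

## 3 The dimension

**Definition** $d(X)=\inf\{k/l: l\ge1,\ X^l\preceq Z^k\}$.

**Lemma 3.1**

i) *$d$ is invariant under automorphisms, and $X\preceq Y$ implies $d(X)\le d(Y)$.*

ii) *$d(X\times Y)\le d(X)+d(Y)$, $\ d(X^l)=l\,d(X)$, and $d(X\cup Y)=\max(d(X),d(Y))$.*

iii) *$d(Z)=1$.*

**Proof.** i) and the first two parts of ii) are immediate. Let $\gamma>d(X),d(Y)$. There is $k_0$ with $X^i,Y^i\preceq Z^{\lfloor\gamma i\rfloor+k_0}$ for all $i$. Up to permuting coordinates, $(X\cup Y)^l$ is a finite union of sets $X^i\times Y^{l-i}$. Hence $(X\cup Y)^l\preceq Z^{\lfloor\gamma l\rfloor+2k_0}$, and $d(X\cup Y)\le\gamma$.

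If $d(Z)<1$, then $Z^{k+1}\preceq Z^k$ for some $k$, say over $C$. By iteration every finite tuple from $Z$ lies in $\mathrm{acl}(C\bar z)$ for some $\bar z\in Z^k$. This contradicts the bound on algebraic closures. □

For $a\in U^m$ and $s\ge1$ define $h_a:(V^s)^m\times W^s\to W^s$ by
$$h_a(v,w)=w+\sum_{i\le m}\beta(a_i,v_i),$$
where $\beta$ is applied coordinatewise. We use these maps as one uses universal hash functions. Long sums of products are also the source of the contradictions in [2].

**Lemma 3.2** *Let $Y\subseteq U$ and $X\subseteq(V^s)^m\times W^s$ be definable. Then either $h_a$ is finite-to-one on $X$ for some $a\in Y^m$, or $Y^m\preceq Y^{m-1}\times X^{r+1}$. The first case holds if $d(Y)>(r+1)d(X)$.*

**Proof.** Suppose $h_a$ has an infinite fibre in $X$. On this fibre $v$ determines $w$, so some coordinate $v_{ij}$ takes infinitely many values. Choose $x^0,\dots,x^r$ in the fibre such that the elements $v^k_{ij}-v^0_{ij}$ $(1\le k\le r)$ are linearly independent. The values $\beta(a_i,v^k_{ij}-v^0_{ij})$ are definable from $x^0,\dots,x^r$ and the other coordinates of $a$. By $(*)$, $a_i$ is algebraic over these elements. If this happens for every $a\in Y^m$, the second case holds. It implies $m\,d(Y)\le(m-1)d(Y)+(r+1)d(X)$. □

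For the rest of this section $\beta$ is balanced. Then $\varepsilon=\min(d(U),d(V))$ is positive by Lemma 3.1. Fix an integer
$$\kappa\ge 2(r+1)n/\varepsilon .$$
We identify $V^m$ with $V^m\times\{0\}\subseteq V^m\times W$.

**Lemma 3.3** *Let $\theta>0$.*

i) *If $E\subseteq Y\times V$ is definable and every fibre $E_y$ has $d(E_y)\le\theta$, then $d(E)\le d(Y)+\kappa\theta$.*

ii) *If $X_1,\dots,X_k\subseteq V$ are definable with $d(X_i)>\theta$, then $d(\prod_i X_i)\ge k\theta/\kappa$.*

**Proof.** i) Since $d(V)\le 1$, we may assume $\kappa\theta<1$. Let $m=\lceil n/(\kappa\theta)\rceil<2n/(\kappa\theta)$. Then $(r+1)m\theta<\varepsilon$.

Take $lm$ elements $(y_i,v_i)$ of $E$ and divide them into $l$ blocks of length $m$. Let $X\subseteq V^m$ be the union, over the blocks, of the products of the fibres $E_{y_i}$ in that block. Then $d(X)\le m\theta$, so some $h_a$ with $a\in U^m$ is finite-to-one on $X$. All $v_i$ are therefore algebraic over the parameters of $E$, the $y_i$, the tuple $a$, and $l$ values of $h_a$. Thus
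$$E^{lm}\preceq Y^{lm}\times U^m\times W^l.$$
Letting $l\to\infty$ we get $d(E)\le d(Y)+n/m\le d(Y)+\kappa\theta$.

ii) Let $m=\lceil n/\theta\rceil\le2n/\theta$. Then $d(X_i^m)>n\ge d(W)$, so no $h_a$ is finite-to-one on $X_i^m$. By Lemma 3.2, $U^m\preceq U^{m-1}\times X_i^{m(r+1)}$. The product of these relations over $i$ gives $k\varepsilon\le m(r+1)\,d(\prod_i X_i)$, which implies the assertion. □

Both lemmas hold also with $U$ and $V$ interchanged.

## 4 Indiscernible parameters

In this section $\beta$ need not be balanced. Fix $I\subseteq U$, and let $B$ range over the finite subsets of $I$. Let $\mathcal C_B$ be the abelian category of $B$-definable subquotients of the spaces $V^i\oplus W^j$, with $B$-definable linear maps. Each object has finitely many subobjects.

**Definition** A *system of negligible spaces* consists of classes $\mathcal N_B\subseteq\mathcal C_B$ such that

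i) $\mathcal N_B$ contains the finite spaces and is closed under isomorphisms, subobjects, quotients, and extensions;

ii) $\mathcal N_B\subseteq \mathcal N_{B'}$ for $B\subseteq B'$, and every elementary bijection $B\to B'$ carries $\mathcal N_B$ to $\mathcal N_{B'}$;

iii) a $B$-definable subspace of $V^k$ that lies in $\mathcal N_{B'}$ for some $B'\supseteq B$ lies in $\mathcal N_B$.

Given such a system, let $\mathcal A_B=\mathcal C_B/\mathcal N_B$ be the Serre quotient. Its subobjects are represented by $B$-definable subspaces. So its objects have finite length $\ell$. Its Hom-sets are finite, since a morphism is determined by its graph. In particular the endomorphism ring of a simple object is a finite field. The *socle* of an object is the sum of its simple subobjects.

For $B\subseteq B'$ there is an exact functor $\mathcal A_B\to\mathcal A_{B'}$, which we omit from the notation. By iii), a nonzero object that embeds in a power of $V$ remains nonzero in $\mathcal A_{B'}$.

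**Lemma 4.1** *Let $b_1,\dots,b_q\in I$ be indiscernible over $B$, with $q\ge3$, and let $B'=B\cup\{b_1,\dots,b_q\}$. Let $P=\bigoplus_\alpha S_\alpha$ in $\mathcal A_B$, where each $S_\alpha$ embeds in $V$ and has a simple socle in $\mathcal A_{B'}$. Let $X_1$ be a nonzero subobject of $P$ in $\mathcal A_{B\cup\{b_1\}}$, and let $X_i$ be its conjugate over $B$ under $b_1\mapsto b_i$. Then $X_3\cap\dots\cap X_q\ne0$ in $\mathcal A_{B'}$.*

**Proof.** Choose a minimal set $\Omega$ with $X_1\cap\bigoplus_{\alpha\in\Omega}S_\alpha\neq0$, and intersect each $X_i$ with this sum. Now the projections $X_i\to S_\alpha$ $(\alpha\in\Omega)$ are monomorphisms. Let $\Sigma_\alpha$ be the socle of $S_\alpha$ in $\mathcal A_{B'}$, and fix $\alpha_0\in\Omega$. The socle of $X_i$ in $\mathcal A_{B'}$ is then the graph of a family of isomorphisms $f_{i,\alpha}:\Sigma_{\alpha_0}\to\Sigma_\alpha$. It suffices to show that $f_{i,\alpha}$ is independent of $i\ge3$.

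Fix $\alpha$ and put $g_i=f_{i,\alpha}^{-1}f_{1,\alpha}$. These elements lie in the finite cyclic group $\mathrm{Aut}(\Sigma_{\alpha_0})$. The projection $R_i$ of $X_i$ to $S_{\alpha_0}\oplus S_\alpha$ is a partial isomorphism extending $f_{i,\alpha}$. So $R_i^{-1}R_1$ is a partial automorphism of $S_{\alpha_0}$ that extends $g_i$ and is defined over $B\cup\{b_1,b_i\}$.

Two nonzero partial automorphisms agree on $\Sigma_{\alpha_0}$ exactly when their graphs have nonzero intersection. By iii) this can be tested over any set of parameters that defines both. Hence the truth of $g_i^k=1$ depends only on the type of $(b_1,b_i)$ over $B$, and that of $g_i=g_2^k$ only on the type of $(b_1,b_2,b_i)$.

By indiscernibility $g_2$ and $g_3$ have the same order. The group is cyclic, so $g_3=g_2^k$ for some $k$. By indiscernibility again, $g_i=g_2^k$ for all $i\ge3$. □

We need the following linear analogue of Hall's marriage theorem.

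**Fact** (see [10]) Let $\mathcal X$ be a linear space of square matrices over an algebraically closed field, with $\dim\mathcal XE_0\ge\dim E_0$ for every subspace $E_0$. Then $\mathcal X\otimes\mathrm{Mat}_m$ contains a nonsingular matrix for some $m$.

**Lemma 4.2** *Let $\kappa$ be a positive integer. For every $B$ one of the following holds.*

i) *Some $B$-definable linear map $V^{\kappa m}\to W^m$, $m\geq 1$, is a monomorphism in $\mathcal A_B$.*

ii) *$V$ has a semisimple subobject $L$ in $\mathcal A_B$ with $\ell(\sum_{b\in B}\beta_bL)<\kappa\,\ell(L)$.*

**Proof.** First we adapt the Fact to a space $\mathcal X$ of maps $E\to E'$ between finite $\mathbb F_p$-spaces. The function $\dim E_0-\dim\mathcal XE_0$ is supermodular, so it has a unique largest maximizer. Over $\overline{\mathbb F}_p$ this maximizer is Galois invariant. Hence the hypothesis survives extension of scalars. We reduce to square matrices by adding to $E$ a summand of dimension $\dim E'-\dim E$, on which all maps are allowed. This gives an injective element of $\mathcal X\otimes\mathrm{Mat}_m$ over a finite field. Restriction of scalars gives one over $\mathbb F_p$, with a larger $m$.

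Now assume that ii) fails. Let $\mathcal X$ be spanned by the $\beta_b$, $b\in B$. For a simple subobject $S$ of $V$, it maps $E_S=\mathrm{Hom}(S,V)$ to $E'_S=\mathrm{Hom}(S,W)$. The failure of ii) gives
$$\dim\mathcal XE_0\ge\kappa\dim E_0$$
for all $\mathrm{End}(S)$-subspaces $E_0$ of $E_S$. The largest maximizer of $\kappa\dim E_0-\dim\mathcal XE_0$ is such a subspace, so the inequality holds for all $\mathbb F_p$-subspaces. Filtering by the summands, it holds also in $E=\bigoplus_S E_S$, where $S$ runs over the isomorphism types.

So the rows $(x_1,\dots,x_\kappa)\in\mathcal X^\kappa$, as maps $E^\kappa\to\bigoplus_S E'_S$, satisfy the hypothesis of the Fact. We obtain an $m\times\kappa m$ matrix over $\mathcal X$ that is injective on every $\mathrm{Hom}(S,V^{\kappa m})$. Its kernel in $V^{\kappa m}$ has no simple subobject, so i) holds. □

**Lemma 4.3** *For every positive integer $\kappa$ there is $c_1=c_1(\kappa,p,r)$ with the following property. Let $D\ge2$ be real, and let $I$ be an indiscernible sequence of at least $c_1\log_2D$ distinct elements of $U$, with a system of negligible spaces. Then for some $B\subseteq I$, either case i) of Lemma 4.2 holds, or the socle of $V$ in $\mathcal A_B$ has length greater than $D$.*

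**Proof.** Assume the contrary. Put $\eta=1/\log_2D\le1$ and $q=p^r+2$. Take $J$ consecutive blocks $b_{j,0},\dots,b_{j,q}$ $(1\le j\le J)$ in $I$, where $J$ is chosen below. For $0\le j\le J$ let $B_j$ consist of the first $j$ blocks and the elements $b_{i,0}$ with $i>j$.

A *$j$-pair* is a semisimple subobject $P=L\oplus Q$ of $V\oplus W$ in $\mathcal A_{B_j}$ that embeds in a power of $V$ and satisfies $\beta_{b_{i,0}}L\subseteq Q$ for all $i>j$. Sums, intersections, and isotypic components of $j$-pairs are $j$-pairs. The socle in $\mathcal A_{B_{j+1}}$ of a $j$-pair is a $(j+1)$-pair. Put
$$\psi_j=\min\{\ell(P)/\ell(L)^{1+\eta}: P=L\oplus Q\text{ a $j$-pair},\ L\ne0\}.$$
Lemma 4.2 gives $\psi_0\le\kappa+1$. Since $\ell(L)^\eta\le D^\eta=2$, we have $\psi_j\ge1/2$. We shall find $\zeta>0$, depending only on $\kappa$, such that

(1) $\psi_j\le\kappa+1$ implies $\psi_{j+1}<e^{-\eta\zeta}\psi_j$.

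For $J=\lceil\ln(2\kappa+2)/(\eta\zeta)\rceil$ this gives the contradiction $\psi_J<1/2$, and it determines $c_1$.

Suppose (1) fails at $j$. Let $P_0=L_0\oplus Q_0$ attain $\psi_j$, and put $\lambda=\ell(L_0)$, $\pi=\ell(P_0)$. Then $\pi\le2(\kappa+1)\lambda$. For a pair $P=L\oplus Q$ define
$$s=\ell(L)/\lambda,\qquad t=\ell(P)/\pi,\qquad \delta(P)=s+(s-t)/\eta .$$
Thus $\delta$ is linear in the lengths, and $\delta(P_0)=1$. For a $(j+1)$-pair we have $t\ge e^{-\eta\zeta}s^{1+\eta}\ge s+\eta s(\ln s-\zeta)$, where $0\ln 0=0$. Hence

(2) $\delta(P)\le s(1+\zeta-\ln s)\le e^\zeta$ for every $(j+1)$-pair.

The same computation with $\zeta=0$ gives $\delta(P)\le1$ for every $j$-pair.

Let $\rho=1/(9(\kappa+1))$. The strictly concave function $s(1-\ln s)$ has its maximum $1$ at $s=1$. So for small $\zeta$, the inequalities (2) and $\delta(P)\ge2-e^\zeta$ force both $s$ and $\delta(P)$ to be close to $1$. Now $t=s+\eta(s-\delta(P))$ and $\eta\le1$. We can therefore fix $\zeta$, depending only on $\rho$, such that

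(3) every $(j+1)$-pair $P$ with $\delta(P)\ge2-e^\zeta$ satisfies $|\ell(P)-\pi|\le\rho\pi$.

Write $b_i$ for $b_{j+1,i}$. Let $P_i=L_i\oplus Q_i$ be the conjugate of $P_0$ under the elementary map that sends $b_0$ to $b_i$ and fixes the rest of $B_j$. Its socle $P_i'$ in $\mathcal A_{B_{j+1}}$ is a $(j+1)$-pair.

Each isotypic component of $P_0$ has $\delta\ge0$, because its complement is a $j$-pair and so has $\delta\le1$. By conjugation the same holds for $P_i$. Passing to the socle multiplies the lengths in each component by a positive integer. Hence $\delta(P_i')\ge1$. By (2),
$$\delta(P_0'\cap P_1')=\delta(P_0')+\delta(P_1')-\delta(P_0'+P_1')\ge2-e^\zeta .$$
So (3) applies to $P_0'$, $P_1'$, and $P_0'\cap P_1'$.

Write $P_0$ as a direct sum of $\pi$ simple objects of $\mathcal A_{B_j}$. Let $P^*$ be the sum of those whose socle in $\mathcal A_{B_{j+1}}$ is simple. Since $\ell(P_0')\le(1+\rho)\pi$, the other summands contribute at most $2\rho\pi$ to $\ell(P_0')$. Also $P_0'\cap P_1'$ has colength at most $2\rho\pi$ in $P_1'$. Therefore $P^*\cap P_1'$ has colength at most $4\rho\pi<\lambda$ in $P_1'$.

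Let $\Gamma_i\subseteq P_i$ be the graph of $\beta_{b_i}$ on $L_i$. The socle of $\Gamma_1$ in $\mathcal A_{B_{j+1}}$ lies in $P_1'$ and has length at least $\lambda$. Hence $\Gamma_1\cap P^*\ne0$. The sequence $b_1,\dots,b_q$ is indiscernible over $B_j$, so Lemma 4.1 applies to $X_i=\Gamma_i\cap P^*$. It gives a nonzero subobject of $V$ on which $\beta_{b_3},\dots,\beta_{b_q}$ agree. But the $p^r$ distinct elements $b_i-b_3$ $(3\le i\le q)$ span a space of linear dimension at least $r$. By $(*)$ their common annihilator is finite, hence negligible. This contradiction proves (1). □

## 5 Subspaces of prescribed dimension

Let $\beta$ be balanced, with $\varepsilon$ and $\kappa$ as in Section 3 and $c_1$ as in Lemma 4.3. Put $c=\kappa(\kappa+1)$ and $\theta_0=\varepsilon/(2\kappa)$.

**Proposition 5.1** *Let $0<\theta\le\theta_0$, and let $I$ be a finite indiscernible sequence of at least $c_1\log_2(1/\theta)$ distinct elements of $U$. Then $V$ has an $I$-definable subspace $K$ with $\theta<d(K)\le c\theta$. The same holds with $U$ and $V$ interchanged.*

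**Proof.** Assume there is no such $K$. A sum of two $I$-definable subspaces with $d\le\theta$ has $d\le2\theta$, hence again $d\le\theta$. So for $B\subseteq I$ there is a largest $B$-definable subspace $V_B$ of $V$ with $d(V_B)\le\theta$. Let $\mathcal N_B$ consist of the objects of $\mathcal C_B$ whose composition factors are finite or occur in $V_B$.

(1) A $B$-definable subspace $X$ of $V^k$ lies in $\mathcal N_B$ if and only if $X\subseteq V_B^k$.

By projecting we may assume $k=1$. Suppose $X\in\mathcal N_B$ and $X\not\subseteq V_B$. Choose $V_B<X'\le X+V_B$ with $X'/V_B$ simple in $\mathcal C_B$. This quotient is finite or occurs in $V_B$, so $d(X'/V_B)\le\theta$. Lemma 3.3 i) gives $d(X')\le(1+\kappa)\theta\le c\theta$. Hence $d(X')\le\theta$, against the choice of $V_B$. The converse is clear.

By (1), $X$ is negligible exactly when all its coordinate projections have $d\le\theta$. This does not depend on $B$. It follows that the $\mathcal N_B$ form a system of negligible spaces.

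(2) If $X\le V^k$ and $f:X\to Y$ is a map in $\mathcal C_B$ with negligible kernel, then $d(X)\le d(Y)+k\kappa\theta$.

Indeed, by (1) the value $f(x)$ confines each coordinate of $x$ to a coset of $V_B$. Apply Lemma 3.3 i) $k$ times.

We now exclude both conclusions of Lemma 4.3 for $D=1/\theta$. Let $X_1,\dots,X_k$ represent independent simple subobjects of $V$ in $\mathcal A_B$. Each has $d(X_i)>c\theta$, and the sum map has negligible kernel. By Lemma 3.3 ii) and (2),
$$k(\kappa+1)\theta\le d\Big(\prod_i X_i\Big)\le1+k\kappa\theta .$$
Hence $k\le D$. If a map $V^{\kappa m}\to W^m$ had negligible kernel, (2) would give $\kappa m\varepsilon\le mn+\kappa m\varepsilon/2$. This contradicts $\kappa>2n/\varepsilon$. □

## 6 The balanced case

**Theorem 6.1** *No balanced bilinear map with few zeros is definable in an $\aleph_0$-categorical structure.*

**Corollary 6.2** *Theorem A holds.*

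**Proof.** The group $V$ has finite exponent, so $V[p]=\{v:pv=0\}$ is infinite for some prime $p$. The restriction of $\beta$ to $V[p]\times V[p]$ is balanced. □

Following [2], an alternating bilinear map on $V$ *has few relations* if there is $k$ such that, for every finite subspace $H$, the kernel $N(H)$ of $\Lambda^2H\to W$ satisfies $\dim N(H)\le k\dim H$.

**Corollary 6.3** *No infinite $\aleph_0$-categorical alternating bilinear map has few relations.*

**Proof.** By Theorem A there are, for every $m$, subspaces $A,B$ of dimension $m$ with $A\cap B=0$ and $\beta(A,B)=0$. Then $\dim N(A+B)\ge m^2$, which exceeds $2km$ for large $m$. □

**Proof of Theorem 6.1.** Suppose $\beta$ is balanced with few zeros. Put $V_t=U$ for even $t$ and $V_t=V$ for odd $t$. Fix $t_0\ge 1$ such that for all $t\ge t_0$
$$2^{-t^2}\le\theta_0,\qquad 2^t\ge c_1(t+1)^2,\qquad 2^t\ge6(r+1)\kappa c .$$
Using Proposition 5.1 we choose recursively, for $t\ge t_0$, definable subspaces $K_t\le V_t$ and tuples $\bar b_t$ such that

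i) $2^{-t^2}<d(K_t)\le c\,2^{-t^2}$, so that $K_t$ is infinite;

ii) $\bar b_t$ is an indiscernible sequence of $2^t$ distinct elements of $K_t$;

iii) $K_{t+1}$ is $\bar b_t$-definable.

Fix an even $J>t_0$. By downward induction from $t=J$ to $t=t_0$ we choose $\bar a_t\in K_t^{2^{t+1}}$ and $w_t\in W^3$. We write $x_t=(\bar b_t,\bar a_t)$ and regard it as an element of $(K_t^3)^{2^t}$. The requirements are that $w_t\in\mathrm{dcl}(x_t,\dots,x_J)$ and that, for $t<J$,

(1) $(x_{t+1},w_{t+1})\in\mathrm{acl}(x_t,w_t)$.

Start with $\bar a_J=0$ and $w_J=0$. Suppose everything above $t$ has been chosen. Let $X$ and $X'$ be the sets of realizations of
$$\mathrm{tp}(x_{t+1},w_{t+1}/\bar b_t)\quad\text{and}\quad \mathrm{tp}(x_{t+1},\dots,x_J/\bar b_t).$$
Then $X\preceq X'$. In a tuple from $X'$, every coordinate of the $i$-th block lies in a conjugate of $K_i$ that is defined over $\bar b_t$ and the earlier blocks. We apply Lemma 3.3 i) one coordinate at a time and obtain
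$$d(X)\le\sum_{i>t}3\cdot2^i\,\kappa c\,2^{-i^2}\le6\kappa c\,2^{-t^2-t}<\frac{d(K_t)}{r+1}.$$
By Lemma 3.2 there is $\bar a_t\in K_t^{2^{t+1}}$ such that $h_{\bar a_t}$ is finite-to-one on $X$. Put $w_t=h_{\bar a_t}(x_{t+1},w_{t+1})$. Since $X$ is $\bar b_t$-definable, (1) holds.

By (1), $\mathrm{acl}(x_{t_0},w_{t_0})$ contains the $2^J$ distinct elements of $\bar b_J$, which lie in $U$. The length and the sorts of $(x_{t_0},w_{t_0})$ do not depend on $J$. This contradicts $\aleph_0$-categoricity. □

## 7 The unbalanced case

For subgroups $H,K$ of a group we write $H\lesssim K$ if $H\cap K$ has finite index in $H$. We write $H\sim K$ if also $K\lesssim H$.

**Definition** $M$ has the *chain condition* if no uniformly definable family of normal subgroups of a definable group contains $H_0,H_1,\dots$ such that $\bigcap_{i\le j}H_i\not\lesssim H_{j+1}$ for all $j$.

**Lemma 7.1** *$M$ has the chain condition if its theory is rosy (in particular, if it is simple), or NTP$_2$ without the strict order property.*

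**Proof.** Suppose $H_0,H_1,\dots$ is a counterexample. Each coset of $\bigcap_{i\le j}H_i$ meets infinitely many cosets of $H_{j+1}$, and these are pairwise disjoint. So the formula expressing membership in a coded coset has infinite local thorn-rank, and the theory is not rosy; compare [6].

In an NTP$_2$ theory, every finite intersection from the family is commensurable with an intersection of boundedly many members [4, Corollary 2.3]. On such intersections $\lesssim$ is a definable preorder, and it has an infinite chain. □

Assume the chain condition from now on. By saturation, the finite sequences as in the definition have bounded length for each family. This has two consequences.

- Every finite intersection of members is commensurable with the intersection of boundedly many of its terms. We always use such *short intersections* as representatives. They are uniformly definable.
- Strict $\lesssim$-chains of finite intersections have bounded length.

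**Lemma 7.2** *Let $\mathcal H$ be a uniformly definable family of subspaces of a space $K$. If every finite subset of $K$ lies in a member of $\mathcal H$, then some member has finite index.*

**Proof.** For finite $F\subseteq K$ let $N_F$ be a $\lesssim$-least short intersection of members containing $F$. Choose $F$ with $N_F$ maximal. For $F'\supseteq F$ we then have $N_{F'}\sim N_F$, with indices bounded independently of $F'$. As $F'\subseteq N_{F'}$, the set $F'$ meets boundedly many cosets of $N_F$. So $N_F$ has finite index. □

**Definition** A definable set $X$ is *small* if $X\preceq U^k$ for some $k$. A space is *$U$-connected* if it has no infinite small definable quotient.

**Lemma 7.3** *Let $K$ be a $B$-definable space.*

i) *If $K$ is not $U$-connected, it has an infinite small $B$-definable quotient.*

ii) *Suppose $K$ is the union of a uniformly definable family $(K_y)_{y\in Y}$ of subspaces of infinite index, with $Y$ small. Then $K$ is not $U$-connected.*

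**Proof.** i) Let $K/K'$ be infinite and small, and let $N$ be a $\lesssim$-least finite intersection of $B$-conjugates of $K'$. Then $K/N$ is infinite and small, and the $B$-conjugates of $N$ are commensurable with bounded indices. Schlichting's theorem [13, Theorem 4.2.4] provides a subgroup commensurable with $N$ and invariant under all automorphisms preserving this family. It is $B$-invariant, hence $B$-definable.

ii) For a finite intersection $N$ of the $K_y$ put $Z_N=\bigcup\{K_y:N\lesssim K_y\}$. Let $\mathrm{ht}(N)$ be the height of $N$ under $\lesssim$ among these intersections. Heights are bounded, and $Z_N=K$ if $\mathrm{ht}(N)=0$. So there is a largest $h$ such that every finite subset of $K$ has a translate in some $Z_N$ with $\mathrm{ht}(N)\ge h$. Fix a finite set $F_0\ni0$ with no translate in any $Z_N$ with $\mathrm{ht}(N)>h$.

For a short intersection $N$ of height at least $h$, let $D_N=\{v:v+F_0\subseteq Z_N\}$, and let $G_N$ be generated by $N$ and $D_N$. We claim that $G_N/N$ is small. Given $v\in D_N$, choose $y_f$ $(f\in F_0)$ with $v+f\in K_{y_f}\gtrsim N$, and put $N'=\bigcap_f K_{y_f}$. Then $N\lesssim N'$ and $v+F_0\subseteq Z_{N'}$. By the choice of $F_0$, $N'\sim N$. Now $F_0$ and the $y_f$ determine $v$ modulo $N'$. So $v+N$ is algebraic over the $y_f$ and fixed parameters. Hence the image of $D_N$ in $K/N$ is small, and so is the group it generates.

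Let $F\ni0$ be finite. Some translate $v+F+F_0$ lies in a set $Z_N$ with $\mathrm{ht}(N)\ge h$. Then $v+F\subseteq D_N$, so $F\subseteq G_N$. The $G_N$ are uniformly definable, and by Lemma 7.2 one of them has finite index. For this $N$, the quotient $K/N$ is infinite and small. □

The last step of the next proof is the argument with locally finite fields of endomorphisms from [3] and [7].

**Proposition 7.4** *If $V$ has no proper infinite $\emptyset$-definable subspace, then $V$ is small.*

**Proof.** If $V$ is not $U$-connected, Lemma 7.3 i) gives a small quotient by a finite subspace, and we are done. So suppose $V$ is $U$-connected.

Call a space negligible if it has a finite series of definable subspaces with small factors. This gives a system as in Section 4, with $I=U$. A negligible $U$-connected space is finite, so $V$ is not negligible. Every $B$-definable space $X$ has a minimal $B$-definable subspace $X^0$ with $X/X^0$ negligible. By Lemma 7.3 i), $X^0$ is $U$-connected.

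(1) The length of $G=V\oplus W$ in $\mathcal A_B$ is bounded independently of $B$.

Consider the subspaces of $G$ that are definable over finite subsets of $U$. Let $K$ be one of them, $U$-connected and defined over $B$. There is $v_K\in K$ such that $K\lesssim K'$ for each of these subspaces $K'$ containing $v_K$. Otherwise we choose a counterexample $K'$ for one representative of each of the finitely many types over $B$ in $K$. The $B$-conjugates of the spaces $K\cap K'$ then cover $K$, against Lemma 7.3 ii).

Let $K'\lesssim K$ be two such $U$-connected subspaces, and suppose an automorphism $\sigma$ sends $v_K$ to $v_{K'}$. Then $\sigma K\sim K'$. The chain $K\gtrsim\sigma K\gtrsim\sigma^2K\gtrsim\cdots$ cannot be strict, so $K'\sim K$. Thus a strict $\lesssim$-chain of these subspaces has no more members than there are types in $G$. A strict chain of subobjects $X_i$ of $G$ in $\mathcal A_B$ gives the strict $\lesssim$-chain of the $X_i^0$. This proves (1).

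Choose $B_0$ for which this length is maximal, and a simple subobject $S$ of $V$ in $\mathcal A_{B_0}$. Then $S$ remains simple over every $B\supseteq B_0$. The direct limit of the finite fields $\mathrm{End}_{\mathcal A_B}(S)$ is a field $F$. By (1) we can choose $b_1,\dots,b_m$ with $\sum_i\beta_{b_i}S\cong S^m$ and $m$ maximal. We add them to $B_0$.

For every $b\in U$ we now have $\beta_b=\sum_i\beta_{b_i}g_i(b)$ on $S$, where the $g_i(b)$ are endomorphisms of $S$ over $B_0\cup\{b\}$. The size of this endomorphism field depends only on $\mathrm{tp}(b/B_0)$, so it is bounded. Hence all $g_i(b)$ lie in one finite subfield of $F$, and infinitely many $\beta_b$ agree on $S$. This contradicts $(*)$. □

## 8 The groups are finite-by-abelian-by-finite

We now allow arbitrary definable abelian groups.

**Theorem 8.1** *Let $M$ be $\aleph_0$-categorical with the chain condition, and let $\beta:U\times V\to W$ be a definable biadditive map. Then there are definable subgroups $U_1\le U$ and $V_1\le V$ of finite index such that $\beta(U_1,V_1)$ generates a finite group.*

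**Corollary 8.2** *Every group definable in such an $M$ has a definable subgroup of finite index with finite derived group. Every definable associative ring has a definable subring $S$ of finite index with $S\cdot S$ finite.*

Together with Lemma 7.1 this is Theorem B. In a stable group with finite derived group the centre has finite index, being a finite intersection of centralizers. So we obtain abelian-by-finite in the stable case. An $\aleph_0$-categorical pseudofinite structure does not have the strict order property [12, Lemma 2.1], so Theorem B covers such groups when they are NTP$_2$.

**Proof of Corollary 8.2.** Let $G$ be a definable group. We first show that it is nilpotent-by-finite, along the lines of [11]. It has a finite characteristic series with characteristically simple factors. By Wilson [14], an infinite factor is elementary abelian, or a Boolean power of a finite nonabelian simple group over an atomless Boolean ring, or a perfect $p$-group.

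In the last two cases the factor has no minimal normal subgroup. For Boolean powers this follows from atomlessness. For the $p$-groups it holds because the centre is trivial, while minimal normal subgroups of locally nilpotent groups are central. So the normal closures of single elements would contain an infinite descending chain. They are uniformly definable and their finite indices are bounded, so this violates the chain condition.

Hence $G$ is soluble-by-finite. By Archer and Macpherson [1], a soluble $\aleph_0$-categorical group is nilpotent-by-finite or interprets the atomless Boolean algebra. The principal ideals of that algebra violate the chain condition. Passing to the Fitting subgroup, we may therefore assume that $G$ is nilpotent.

We reduce to class 2 as in [12]. Apply induction on the class to $G/Z$, where $Z=Z(G)$. After passing to a definable subgroup of finite index, $G'Z/Z$ is finite and central in $G/Z$. For $g\in G'$ and $x\in G$, the commutator $[g,x]$ is then central, is bimultiplicative, and depends only on $gZ$ and $x$. The Hall–Witt identity gives $[[a,b],G]\subseteq[G',a][G',b]$, which is finite. Finitely many commutators generate $G'$ modulo $Z$, so $\gamma_3(G)$ is finite. Now apply Theorem 8.1 to the commutator map $G/G'\times G/G'\to G'/\gamma_3(G)$.

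For a ring, Theorem 8.1 gives a definable additive subgroup $R$ of finite index with $R^2$ finite. Here $R^k$ is the additive group generated by the $k$-fold products. Suppose $k\ge2$ and $R^k$ is finite. It is generated by finitely many products $ab$ with $a\in R$ and $b\in R^{k-1}$, and $abR\subseteq aR^k$. So $R^{k+1}$ is finite. There are only finitely many distinct $R^k$, and $S=\sum_{k\ge1}R^k$ is as required. □

We use the following version of a theorem of B. H. Neumann.

**Fact** ([5, Section 5]) Let $H\le U$ and $K\le V$ be definable, with $\beta(a,K)$ finite for every $a\in H$. Then $K$ has a definable subgroup $K_1$ of finite index such that $\beta(H,K_1)$ generates a finite group.

**Proof of Theorem 8.1.** Let $a^\perp=\ker\beta_a$ and $U_0=\{a:V\lesssim a^\perp\}$. If $U_0$ has finite index, the Fact gives the result. Assume it has infinite index. By the Fact we may shrink $V$ by finite index and factor $W$ by a finite group, so that $\beta(U_0,V)=0$. Replace $U$ by $U/U_0$. Now $U$ is infinite, and $a^\perp$ has infinite index for every $a\ne0$.

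For a nonempty finite intersection $K$ of groups $a^\perp$ with $a\ne0$, put $H_K=\{a:K\lesssim a^\perp\}$. If $K$ is $\lesssim$-least, then $H_K=U$. So we can choose $K$ to be $\lesssim$-maximal subject to $H=H_K$ being infinite. Take $K_1$ as in the Fact, and let $F$ be the finite group generated by $\beta(H,K_1)$.

(1) The induced map $H\times V/K_1\to W/F$ has few zeros.

Both $H$ and $V/K_1$ are infinite. Suppose that $A\le H$ and $B/K_1$ are infinite and $\beta(A,B)\subseteq F$. Let $K'$ be a $\lesssim$-least finite intersection of the $a^\perp$ with $0\neq a\in A$. Then $A\subseteq H_{K'}$. Moreover $K\lesssim B\lesssim K'$ and $B\not\lesssim K$. This contradicts the maximality of $K$, and proves (1).

Choose a prime $p$ with $H[p]$ infinite. The group $p(V/K_1)$ annihilates $H[p]$, so it is finite by (1). Hence $(V/K_1)[p]$ is infinite. Name the parameters used so far, and restrict the map to minimal infinite $\emptyset$-definable subspaces of $H[p]$ and $(V/K_1)[p]$. The restriction still has few zeros. By Proposition 7.4, applied on both sides, it is balanced. This contradicts Theorem 6.1. □
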